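\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\les}{\lesssim}
\newcommand{\nb}{\nabla}
\newcommand{\ld}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\vk}{\varkappa}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\wt}{\widetilde}
\newcommand{\step}[2]{\smallskip\noindent{\bf #1:} #2}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
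\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[FPU and KdV at the sharp regularity]{The continuum limit of the Fermi-Pasta-Ulam system at the sharp regularity $H^{-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the infinite Fermi-Pasta-Ulam (FPU) system with a general potential. We prove that its continuum limit to two counter-propagating Korteweg-de Vries (KdV) waves holds for initial data in $H^s(\R)$, $-1\le s\le 0$, on every bounded time interval and in the $H^s$-norm itself. The limit fails for $s<-1$. Below $L^2$, the limit was known only for $s>-\frac34$, for short times, and with a loss of derivatives, by work of Koch and Liu (2026). Our main step is to show that the $H^{-1}$-level energies of the Toda lattice are almost conserved by the non-integrable FPU flow.
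\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Fermi-Pasta-Ulam system}

The Fermi-Pasta-Ulam (FPU) system models a chain of particles joined by nonlinear springs. The relative displacements $r_n$ and the momenta $p_n$ evolve by
\begin{equation}\label{FPU}
\dt r_n=p_{n+1}-p_n,\qquad \dt p_n=V'(r_n)-V'(r_{n-1}),\qquad n\in\Z .
\end{equation}
As in \cite{HKY,KL}, we assume throughout that
\begin{equation}\label{Vcond}
V\in C^5(\R),\qquad V(0)=V'(0)=0,\qquad V''(0)=V'''(0)=1 .
\end{equation}
The Hamiltonian $\sum_n(\frac12p_n^2+V(r_n))$ is conserved, so that small data in $\ell^2$ have unique global solutions. The choice $V(r)=e^r-1-r$ gives the Toda lattice, which is completely integrable.

The link between long FPU waves and the Korteweg-de Vries (KdV) equation goes back to Zabusky and Kruskal \cite{ZK}. Schneider and Wayne \cite{SW} justified it for smooth data, and Hong, Kwak, and Yang \cite{HKY} for data in $H^s$, $s>\frac34$, on short time intervals. Koch and Liu reached arbitrary time intervals, first for the Toda lattice in $H^1$ \cite{KLtoda} and then for general potentials in $L^2$, with the error measured in $H^{-1}$ \cite{KL}. Independently, Hong and Jang \cite{HJ} obtained long-time $L^2$-error bounds for data in $H^s$, $0<s\le1$.

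The roughest data treated so far are those of \cite[Theorem~1.2~(i)]{KL}: for $-\frac34<s<0$, the limit holds on a short time interval, with the error measured in $H^{s-\delta}$. On the other hand, KdV is globally well-posed in $H^{-1}(\R)$ by Killip and Vi\c{s}an \cite{KV}, and ill-posed in $H^s(\R)$ for $s<-1$ by Molinet \cite{Mol}. In \cite[Remark~1.4]{KL}, Koch and Liu ask about the continuum limit for $s\ge-1$, and suggest that one may have to restrict to the Toda lattice.

In this paper, we prove the continuum limit in the whole range $-1\le s\le0$, for every potential satisfying \eqref{Vcond}, on arbitrary time intervals, and with no loss of derivatives.

\subsection{Continuum limit for the FPU system}

We use the setting of \cite{KL}. For $0<h\le1$, let $(r,p)$ be an $\ell^2$-solution to \eqref{FPU} depending on $h$, and set $r^h(t,hn)=h^{-2}r_n(t/h^3)$. Let $\EE$ be the operator extending a function in $L^2(h\Z)$ to the function in $L^2(\R)$ with Fourier support in $[-\frac\pi h,\frac\pi h]$, and let $\nb_h$ be the multiplier with symbol $\frac{2i}h\sin\frac{h\xi}2$. The right- and left-moving components and their profiles are
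\[
r^h_\pm=\tfrac12\big(\EE r^h\mp h^2\nb_h^{-1}\EE\dt r^h\big),\qquad u^h_\pm(t,x)=r^h_\pm\big(t,x\pm\tfrac t{h^2}\big).
\]
Prescribing $(r,p)(0)\in\ell^2\times\ell^2$ is the same as prescribing two real functions $r^h_\pm(0)\in L^2(\R)$ with Fourier support in $[-\frac\pi h,\frac\pi h]$. The limiting equations are\footnote{The sign of the nonlinearity is that of \cite{HJ} and of the Duhamel formula in \cite[Section~3]{KL}.}
\begin{equation}\label{KdV}
\dt u_\pm\pm\tfrac1{24}\dx^3u_\pm\pm\tfrac14\dx(u_\pm^2)=0 .
\end{equation}
By \cite[Theorem~5.1]{KV}, if Schwartz data converge in $H^{-1}(\R)$, then the corresponding solutions converge in $C([-T,T];H^{-1}(\R))$ for every $T$. The solution to \eqref{KdV} with data in $H^{-1}(\R)$ means this limit.

\begin{theorem}[Continuum limit for the FPU system]\label{THM:main}
Assume \eqref{Vcond} and let $T>0$ be arbitrary.

\smallskip\noindent
\textup{(i) (Convergence)} Let $-1\le s\le0$ and $u_{\pm,0}\in H^s(\R)$, and let $u_\pm$ be the solution to \eqref{KdV} with data $u_{\pm,0}$. Suppose that $r^h_\pm(0)\to u_{\pm,0}$ in $H^s(\R)$ as $h\to0$. Then $r^h$ is global for small $h$, and $u^h_\pm\to u_\pm$ in $C([-T,T];H^s(\R))$. Equivalently,
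\begin{align*}
&\big\|\EE r^h-e^{-\frac t{h^2}\dx}u_+-e^{\frac t{h^2}\dx}u_-\big\|_{C([-T,T];H^s)}\longrightarrow0,\\
&\big\|h^2\nb_h^{-1}\EE\dt r^h+e^{-\frac t{h^2}\dx}u_+-e^{\frac t{h^2}\dx}u_-\big\|_{C([-T,T];H^s)}\longrightarrow0 .
\end{align*}

\noindent
\textup{(ii) (Sharpness)} Let $s<-1$. There exist $u_{+,0}\in H^\infty(\R)$, a sequence $h\to0$, and global solutions with $r^h_-(0)=0$ and $r_+^h(0)\to u_{+,0}$ in $H^s(\R)$, such that $u^h_+$ does not converge to $u_+$ in $\mathcal D'((0,T)\times\R)$.
\end{theorem}

The proof includes uniform-in-$h$ bounds in $H^s$ on arbitrary time intervals. With them, the local-in-time error estimate of \cite{KL} becomes global.

\begin{corollary}[Global-in-time rate]\label{COR:rate}
Let $-\frac34<s<0$, $0<\delta\le1$, and $\delta<\frac32+2s$. Suppose that $r^h_\pm(0)$ and $u_{\pm,0}$ \textup(which may depend on $h$\textup) are bounded in $H^s(\R)$, and that $\|r^h_\pm(0)-u_{\pm,0}\|_{H^{s-\delta}}\les h^{\frac25\delta}$. Then, for every $T>0$, there is $C_T$ such that for all small $h$,
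\[
\|u^h_\pm-u_\pm\|_{C([-T,T];H^{s-\delta})}\le C_Th^{\frac25\delta}.
\]
\end{corollary}

Let us describe the proof of Theorem~\ref{THM:main}. Below $s=-\frac34$ the KdV flow is not uniformly continuous on bounded sets \cite{CCT}, so a contraction argument as in \cite{KL} is not available. We regard \eqref{FPU} as the Toda lattice with a cubic forcing, and use two classical lattice Miura maps (see \cite{Sur}). The first leads to the Volterra lattice and provides $H^{-1}$-level energies $E_\ka$, as the Miura map does for KdV in \cite{BK}. The second leads to the modified Volterra lattice. It removes the quadratic nonlinearity for both directions of propagation, and yields dispersive bounds on intervals of length $h^{-2}$ in the time of \eqref{FPU}.

The energies have size $h$ and the KdV time scale is $h^{-3}$. Hence we must show that $E_\ka$ changes by $o(h^2)$ on each of these intervals. This is the key estimate, Proposition~\ref{PROP:key}. To leading order, $\dt E_\ka$ is a quartic expression with a coefficient that depends nonlocally on the solution. The interactions that conserve the wave number form an exact derivative. The remaining (umklapp) interactions have genuine resonances, but we show that they split into an exact derivative and products of two null forms.

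The same estimate gives a lattice version of Kato's local smoothing \cite{Kato}, and hence compactness. Every limit is a weak solution to the Gardner equation. We identify it by a uniqueness argument, and recover strong convergence from the convergence of the energy.

\begin{remark}
Several ideas come from earlier work. Toda integrals have long been used as adiabatic invariants for FPU; see \cite{GMMP} for a rigorous result under the Gibbs measure. Short-time dispersive bounds are combined with corrected energies in \cite{KT}, and our treatment of the quartic terms is in the spirit of the density-flux identities of \cite{IT}. Compactness and uniqueness are used for a continuum limit in \cite{KOVW}.

The uniqueness statement, Proposition~\ref{PROP:uniq}, is a variant of theorems of Klaus, Koch, and B.~Liu \cite{KKL} and Ouyang \cite{Ouy}. They assume, respectively, spatial decay of the local smoothing norms and strong continuity in time, and we know neither in advance. We therefore give a direct proof. It follows the method of commuting flows \cite{KV}, with the Darboux transformation as a discrete time step (cf.\ \cite{LB}).
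\end{remark}

\begin{remark}
Since we argue by compactness, we obtain no rate of convergence for $s\le-\frac34$. The estimates of \cite{KL} are used only for Corollary~\ref{COR:rate}.
\end{remark}

\subsection{Organization of the paper}

Section~\ref{SEC:note} contains notations and dispersive estimates. The Miura maps are introduced in Section~\ref{SEC:ref}. We prove the key estimate in Section~\ref{SEC:key} and deduce the uniform bounds in Section~\ref{SEC:bdd}. Section~\ref{SEC:uniq} treats uniqueness for the limiting equation. Theorem~\ref{THM:main} and Corollary~\ref{COR:rate} are proved in Section~\ref{SEC:conv}.

\section{Notations, function spaces, and preliminary lemmas}\label{SEC:note}

\subsection{Notations}

Implicit constants may depend on $V$. For sequences, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $\ell^2(\Z)$, and $\widehat a(\theta)=\sum_ka_ke^{-ik\theta}$, $\theta\in\T=\R/2\pi\Z$. With $(Sa)_k=a_{k+1}$, we set
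\[
\nb=S-1,\qquad D=S-S^{-1},\qquad \Delta=S+S^{-1}-2,\qquad \LL=\dt+D .
\]
The symbol of $D$ is $2i\sin\theta$. For $0<\ka\le1$ we write $\mu=2\cosh\ka-2\sim\ka^2$. The kernel of $(\mu-\Delta)^{-1}$ is $e^{-\ka|k|}/(2\sinh\ka)$. We define
\[
\|a\|_\ka=\|(\mu-\Delta)^{-\frac12}a\|,\qquad N_\ka(a)=\|(\ka+|D|)^{-1}a\|\sim\|a\|_\ka+\|(-1)^ka\|_\ka ,
\]
and note that
\begin{equation}\label{Nka}
N_\ka(a)\les\min\big(\ka^{-1}\|a\|,\ \ka^{-\frac12}\|a\|_{\ell^1}\big).
\end{equation}

The symbol $[a]$ denotes any sequence of the form $(\sum_j\alpha_j|S^ja|^2)^{1/2}$, where the weights $\alpha_j\ge0$ do not depend on time and $\sum_j\alpha_j\les1$. The weights may change from one occurrence to the next. Thus the pointwise bounds $O([a])$ and $O([a]^2)$ are preserved by translations and by convolutions with kernels bounded in $\ell^1$.

For a smooth function $\Phi$ of one or several variables, let $T_\Phi(a,b)=\Phi(a)-\Phi(b)-\Phi'(b)(a-b)$. We have the discrete chain rule
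\begin{equation}\label{chain}
\big(\LL\Phi(a)-\Phi'(a)\LL a\big)_k=\big(D\Phi(a)-\Phi'(a)Da\big)_k=T_\Phi(a_{k+1},a_k)-T_\Phi(a_{k-1},a_k).
\end{equation}
For bounded $a$, the right-hand side is $O([\nb a]|\Delta a|+[\nb a]^3)$.

\subsection{Dispersive estimates}

For dyadic $M\le1$, let $P_M$ be the Fourier projection onto $\{\frac M2<|\sin\theta|\le M\}$. Let $P_R$ and $P_L$ be the projections onto $\{|\theta|\le\frac\pi4\}$ and $\{|\theta-\pi|\le\frac\pi4\}$. For an interval $I=[t_0,t_1]$, set
\[
\|a\|_B=\sum_MM^{\frac12}\|P_Ma\|,\qquad\|a\|_\U=\|a(t_0)\|+\|\LL a\|_{L^1(I;\ell^2)},\qquad\|a\|_{\U_B}=\sum_MM^{\frac12}\|P_Ma\|_\U .
\]
Then $\|a\|_{\ell^\infty}+\|Da\|\les\|a\|_B\les\|a\|^{\frac12}\|Da\|^{\frac12}$. For functions on $I\times\Z$, we write $L^p=L^p(I\times\Z)$.

\begin{lemma}\label{LEM:disp}
Uniformly in $I$ and $M$, we have
\begin{gather}
\|a\|_{L^8}+M^{\frac16}\|P_Ma\|_{L^6}+M^{\frac14}\|P_Ma\|_{L^4_t\ell^\infty}\les\|a\|_\U,\label{str}\\
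\|a\Delta b-b\Delta a\|_{L^2}+\|P_Ra\,P_Lb\|_{L^2}+M\|P_{\le M/4}a\,P_Mb\|_{L^2}\les\|a\|_\U\|b\|_\U,\label{bil}\\
\|a^2DP_Mb\|_{L^2}\les\|a\|_\U\min\big(M^{\frac12}\|a\|_\U,\|a\|_{\U_B}\big)\|P_Mb\|_\U .\label{tri}
\end{gather}
In particular, $\|a^2Db\|_{L^2}\les\|a\|_\U^2\|b\|_{\U_B}$.
\end{lemma}

\begin{proof}
By Duhamel's formula and Minkowski's inequality, it suffices to prove \eqref{str} and \eqref{bil} when $\LL a=\LL b=0$. By van der Corput's lemma, the kernels of $e^{-tD}$ and $e^{-tD}P_M$ are $O(|t|^{-1/3})$ and $O(|Mt|^{-1/2})$. The $TT^*$ argument gives \eqref{str}.

Off a null set, the map $(\theta_1,\theta_2)\mapsto(\theta_1+\theta_2,\sin\theta_1+\sin\theta_2)$ from $\T^2$ to $\T\times\R$ is at most two-to-one, with Jacobian $|\cos\theta_1-\cos\theta_2|$. By Plancherel's identity, a bilinear multiplier with symbol $O(|\cos\theta_1-\cos\theta_2|^{1/2})$ therefore maps pairs of free waves boundedly into $L^2$. This applies to the three terms in \eqref{bil}; for the last one, use $2|\cos\theta_1-\cos\theta_2|\ge|\sin^2\theta_1-\sin^2\theta_2|$.

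For \eqref{tri}, let $A$ be the minimum on the right-hand side, $a_1=P_{\le M/4}a$, and $a_2=a-a_1$. Then $\|a_1\|_{L^\infty}\les A$, and \eqref{bil} bounds $a_1^2DP_Mb$. Also, $\|a_2\|_{L^6}\les M^{-1/6}\|a_2\|_\U$ and $\|a_2\|_\U^2\les M^{-1/2}A\|a\|_\U$. So H\"older's inequality and \eqref{str} bound $a_2^2DP_Mb$.
\end{proof}

\section{Reformulation of equations}\label{SEC:ref}

\subsection{The forced Toda lattice}

We interleave the unknowns by $\gamma_{2n}=r_n$ and $\gamma_{2n-1}=-p_n$. Let $f_{2n}=V'(r_n)-e^{r_n}+1$ and $f_{2n-1}=0$. Then \eqref{FPU} reads
\begin{equation}\label{geq}
\dt\gamma_k=-(D\gamma)_k\quad(k\text{ even}),\qquad\dt\gamma_k=-(De^\gamma)_k-(Df)_k\quad(k\text{ odd}).
\end{equation}
By \eqref{Vcond}, there is a constant $\beta$ such that
\begin{equation}\label{fexp}
f_k=\beta\big(1+(-1)^k\big)\gamma_k^3+O(\gamma_k^4).
\end{equation}
Put $\gamma^+=\gamma$ and $\gamma^-_k=(-1)^k\gamma_k$. From the definitions,
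\begin{equation}\label{rhat}
\widehat{r^h_\pm}(t,\xi)=\tfrac1{2h}\widehat{\gamma^\pm}\big(\tfrac t{h^3},\tfrac{h\xi}2\big),\qquad|\xi|\le\tfrac\pi h .
\end{equation}
Both $\gamma^-(-t)$ and $\gamma_{-k}(-t)$ solve \eqref{geq}. Hence it suffices to prove Theorem~\ref{THM:main}~(i) for $u^h_+$ and $t\ge0$.

\subsection{The first Miura map}

For $0<\ka\le1$ and $W\in\ell^2$, define
\[
c_k=e^{(-1)^k(\ka+W_k)},\qquad\bar c_k=e^{(-1)^k\ka},\qquad Z_k=(-1)^k(c_k-\bar c_k),
\]
so that $\partial Z_k/\partial W_k=c_k$, and
\[
\M_\ka(W)_k=W_k-W_{k+1}\quad(k\text{ even}),\qquad\M_\ka(W)_k=Z_k-Z_{k+1}\quad(k\text{ odd}).
\]
The equation $\gamma=\M_\ka(W)$ says that
\begin{equation}\label{volt}
c_{2n}c_{2n+1}=e^{r_n},\qquad c_{2n-1}+c_{2n}=2\cosh\ka+p_n .
\end{equation}
The derivative $\A=\A_W$ of $\M_\ka$ at $W$ and its adjoint are
\begin{align*}
(\A a)_k&=a_k-a_{k+1},&(\A^*b)_k&=b_k-c_kb_{k-1}&&(k\text{ even}),\\
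(\A a)_k&=c_ka_k-c_{k+1}a_{k+1},&(\A^*b)_k&=c_kb_k-b_{k-1}&&(k\text{ odd}).
\end{align*}
At $W=0$, this gives
\begin{equation}\label{fact}
\A_0\bar c^{-1}\A_0^*=\mu-\Delta .
\end{equation}

\begin{lemma}\label{LEM:miura}
\textup{(i)} If $\|W\|\le\sqrt\ka$, then $\A_W$ is invertible on $\ell^2$, and the kernel of its inverse is $O(e^{-\ka|k-l|/2})$.

\noindent\textup{(ii)} There are absolute constants $\eps_1,\eps_2>0$ such that $\|W-W'\|\sim\|\M_\ka(W)-\M_\ka(W')\|_\ka$ on the ball $\{\|W\|\le\eps_1\sqrt\ka\}$, and $\M_\ka$ has a smooth inverse from $\{\|\gamma\|_\ka\le\eps_2\sqrt\ka\}$ into this ball.
\end{lemma}

\begin{proof}
(i) The equation $\A a=b$ is a recursion $a_{k+1}=\alpha_ka_k+O(b_k)$, with $\alpha_k=1$ for even $k$ and $\alpha_k=e^{-2\ka-W_k-W_{k+1}}$ for odd $k$. By the Cauchy-Schwarz inequality, a product of $j$ consecutive $\alpha_k$ is $\les e^{-\ka j+\sqrt{\ka j}}\les e^{-\ka j/2}$.

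(ii) By \eqref{fact}, $\|\A_0^{-1}b\|\sim\|b\|_\ka$. The remainder $Q=\M_\ka-\A_0$ satisfies $\|Q(W)-Q(W')\|_{\ell^1}\les(\|W\|+\|W'\|)\|W-W'\|$. We conclude by \eqref{Nka} and the contraction principle.
\end{proof}

Until the end of Section~\ref{SEC:key}, $\gamma$ solves \eqref{geq} on an interval $I$, and for some $0<\ld\le1$,
\begin{equation}\label{H}
N_\ld(\gamma(t))\le\eps_0\sqrt\ld\qquad\text{for all }t\in I,
\end{equation}
where $\eps_0$ is a small absolute constant. All estimates are uniform in $\ld$ and $\ka\in[\ld,1]$. We set
\[
W=\M_\ka^{-1}(\gamma),\qquad W^\pm=\M_\ld^{-1}(\gamma^\pm),\qquad\om_+=[W^+],
\]
and define the energy
\[
E_\ka(\gamma)=\sum_k\rho_k,\qquad\rho_k=c_k-\bar c_k-\bar c_k\log(c_k/\bar c_k)=\tfrac12\bar c_kW_k^2+O(|W_k|^3).
\]
Then $\partial\rho_k/\partial W_k=Z_k$ and
\begin{equation}\label{coer}
E_\ka(\gamma^+)+E_\ka(\gamma^-)\sim N_\ka(\gamma)^2 .
\end{equation}
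The gradient of $E_\ka$ with respect to $\gamma$ is $\psi=(\A^*)^{-1}Z$.

\begin{lemma}\label{LEM:volt}
\textup{(i)} With $F=-\A^{-1}Df$, we have
\begin{equation}\label{Weq}
\dt W=-DZ+F,\qquad\dt\rho_k=Z_{k-1}Z_k-Z_kZ_{k+1}+Z_kF_k,\qquad\dt E_\ka=\langle Z,F\rangle=\langle D\psi,f\rangle .
\end{equation}
Moreover, with $\wt f_k=f_k+f_{k-1}$,
\begin{equation}\label{Fbd}
|F|\les|\wt f|+e^{-\ka|\cdot|/2}*\big((\ka+|W|)|\wt f|\big),\qquad\|F\|\les\|f\| .
\end{equation}
\textup{(ii)} We have $|\psi|\le\frac12$, and $\zeta=\log(1+\psi)$ satisfies
\begin{equation}\label{zeta}
|\nb\zeta|+\ka|\zeta|\les\om_+,\qquad(\mu-\Delta)\zeta=\gamma+O(\om_+^2).
\end{equation}
\textup{(iii)} We have $\|\LL\psi\|\les\ka^{-1}\|f\|+\|\gamma\,\om_+\|$.
\end{lemma}

\begin{proof}
(i) For even $k$, $(\A DZ)_k=(D\gamma)_k$. For odd $k$, $(\A DZ)_k=c_{k+1}c_{k+2}-c_{k-1}c_k=(De^\gamma)_k$. Since $\A\dt W=\dt\gamma$, we get \eqref{Weq}. Next, $\A\wt f+Df$ vanishes at even $k$ and equals $(c_k-1)\wt f_k-(c_{k+1}-1)\wt f_{k+1}$ at odd $k$. Now \eqref{Fbd} follows from Lemma~\ref{LEM:miura}~(i), Young's inequality, and $\|W\|\le\sqrt\ka$.

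(ii) By the mean value theorem, there is $\wt W$, lying pointwise between $W$ and $W^+$, such that
\[
\A_{\wt W}(W-W^+)=\M_\ka(W)-\M_\ka(W^+)=\M_\ld(W^+)-\M_\ka(W^+)=O(\ka\om_+).
\]
Lemma~\ref{LEM:miura}~(i) gives $|W|\les\om_+$, and then $\ka|\psi|\les\om_+$ and $|\psi|\les\ka^{-1/2}\|W\|\les\eps_0$. Let $\psi^o_k=\psi_k$ for odd $k$ and $\psi^o_k=\psi_{k-1}$ for even $k$. The equation $\A^*\psi=Z$ can be written as $\A_0^*\psi=(1+\psi^o)Z$. Hence $|\nb\psi|\les\om_+$, and $\bar c^{-1}\A_0^*\psi=(1+\psi)W+O(\om_+^2)$. Applying $\A_0$ and using \eqref{fact}, we obtain $(\mu-\Delta)\psi=(1+\psi)\gamma+O(\om_+^2)$. Taylor's theorem gives \eqref{zeta}.

(iii) Let $\chi_k=\dt\psi_k+e^{\gamma_k}(D\psi)_k$ for even $k$ and $\chi_k=(\LL\psi)_k$ for odd $k$. We differentiate $Z=\A^*\psi$, using $\dt c_k=c_k(c_{k+1}-c_{k-1}+(-1)^kF_k)$ and \eqref{volt}. For even $k$,
\[
\dt Z_k+c_k(DZ)_k=\dt\psi_k+c_kc_{k+1}(D\psi)_k-c_k(\LL\psi)_{k-1}-c_kF_k\psi_{k-1},
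\]
and for odd $k$,
\[
\dt Z_k+c_k(DZ)_k=c_k(\LL\psi)_k-\dt\psi_{k-1}-c_{k-1}c_k(D\psi)_{k-1}-c_kF_k\psi_k .
\]
The left-hand sides equal $c_kF_k$. Thus $\A^*\chi=c(1+\psi^o)F$, and so $\|\chi\|\les\ka^{-1}\|f\|$. Finally, $|\LL\psi-\chi|\les|\gamma|\om_+$.
\end{proof}

\subsection{The second Miura map}

Let $c^\pm$, $Z^\pm$ be the sequences associated with $W^\pm$ and the parameter $\ld$, and let $C=\cosh\ld$. Define
\[
z_{2n}=\frac{c^+_{2n}-c^-_{2n}}{c^+_{2n}+c^-_{2n}}=\tanh\frac{W^+_{2n}-W^-_{2n}}2,\qquad z_{2n-1}=1-\frac{c^+_{2n}+c^-_{2n}}{2C}.
\]
Since $c^\pm$ satisfies \eqref{volt} with $p$ replaced by $\pm p$, we have
\begin{equation}\label{ger}
c^\pm_{2n}=C(1-z_{2n-1})(1\pm z_{2n}),\qquad c^\pm_{2n+1}=C(1\mp z_{2n})(1+z_{2n+1}).
\end{equation}
We subtract the equilibrium by setting $w_{2n}=z_{2n}$ and $w_{2n-1}=-z_{2n-1}-\tanh\ld$, and we introduce the majorants
\[
\om=[w],\qquad\om_-=[\nb w],\qquad\Lambda=\ld+\om,\qquad\om'=[Dw]+\Lambda\om .
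\]

\begin{lemma}\label{LEM:w}
We have $\|w\|\les\eps_0\sqrt\ld$ and
\begin{gather}
W^+=(1+S^{-1})w+O(\Lambda\om),\qquad\gamma=-\nb W^++O(\ld\om_++\om_+^2)=-Dw+O(\Lambda\om),\label{wrel}\\
\|\LL w\|+\|f\|\les\|\Lambda^2Dw\|+\|\Lambda^3\om\|,\label{weq}\\
N_\ka(Dw)+N_\ka(\nb W^+)\les N_\ka(\gamma)+\ld\ka^{-\frac12}.\label{wN}
\end{gather}
In particular, $\om_\pm\les\om$ and $|\gamma|\les\om'\les\om$.
\end{lemma}

\begin{proof}
The first bound is clear from the definition, and \eqref{wrel} follows by expanding the logarithm of \eqref{ger} and the definition of $\M_\ld$. Together with \eqref{Nka}, it gives \eqref{wN}. By Lemma~\ref{LEM:volt}~(i) for $\gamma(t)$ and $\gamma^-(-t)$,
\[
\dt W^\pm_{2n}=\pm(c^\pm_{2n+1}-c^\pm_{2n-1})+F^\pm_{2n},\qquad\|F^\pm\|\les\|f\| .
\]
Inserting this into the definition of $z$ and using \eqref{ger}, we obtain the forced modified Volterra lattice $\dt z=C(1-z^2)Dz+O_{\ell^2}(\|f\|)$. That is,
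\[
\LL w=\big(1-C(1-z^2)\big)Dw+O_{\ell^2}(\|f\|).
\]
Since $|f|\les|\gamma|^3\les\om^2(|Dw|+\Lambda\om)$, we get \eqref{weq}.
\end{proof}

\section{The key energy estimate}\label{SEC:key}

In this section we assume \eqref{H} on an interval $I$ with $|I|\le c_0\ld^{-2}$, where $c_0\le1$ is a small constant. We set
\[
\nu=\ld+\sup_{t\in I}\|w(t)\|_B,\qquad\eta_\ka=\sup_{t\in I}N_\ka(\gamma(t))+\ld\ka^{-\frac12}.
\]
Both quantities are $\les\sqrt\ld$.

\begin{proposition}\label{PROP:key}
Let $\ld\le\ka\le1$. Then
\begin{equation}\label{key1}
\Big|\int_I\langle D\psi,f\rangle\,dt\Big|\les\ld\nu(\nu+\eta_\ka).
\end{equation}
Moreover, if $\phi:I\times\Z\to\R$ satisfies $|\phi|\les1$, $|\nb\phi|\les\ld$, $|\Delta\phi|\les\ld^2$, and $|\LL\phi|\les\ld^3$, then
\begin{equation}\label{key2}
\Big|\int_I\langle\phi D\psi,f\rangle\,dt\Big|\les\ld^{\frac32}\nu .
\end{equation}
\end{proposition}

\subsection{Short-time bounds}

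We write $\OO_1$ for any function with $L^2(I\times\Z)$-norm $\les\nu$, and $\OO_2$ for any function with $L^2(I\times\Z)$-norm $\les\ld\nu$.

\begin{lemma}\label{LEM:short}
We have $\|w\|_\U\les\sqrt\ld$, $\|w\|_{\U_B}+\|\Lambda\|_{L^\infty}\les\nu$, and $\|\Lambda^3\om\|_{L^2}\les\ld^2$. The functions $\LL w$, $f$, $\Lambda^2\om'$, and $\Lambda\om_+\om_-$ are $\OO_2$. Consequently, $\Lambda\om'$ and $\om_+\om_-$ are $\OO_1$.
\end{lemma}

\begin{proof}
Suppose that $\|\LL w\|_{L^1\ell^2}\le\nu$. Then the bounds in $\U$ and $\U_B$ hold. Lemma~\ref{LEM:disp}, applied to translates of $w$, gives
\[
\|\Lambda^2[Dw]\|_{L^2}\les\ld^2|I|^{\frac12}\nu+\ld\nu\les\ld\nu,\qquad\|\Lambda^3\om\|_{L^2}\les\ld^3|I|^{\frac12}\ld^{\frac12}+\|w\|_{L^8}^4\les\ld^2 .
\]
By \eqref{weq}, $\LL w$ and $f$ are $\OO_2$, and so $\|\LL w\|_{L^1\ell^2}\les\sqrt{c_0}\,\nu$. For small $c_0$, a continuity argument in the right endpoint of $I$ removes the supposition.

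The symbol of $1+S^{-1}$ vanishes at $\pi$, and that of $\nb$ at $0$. So \eqref{wrel} gives, for each $j$,
\[
W^+=P_Ra+Da'+O(\Lambda\om),\qquad S^j\nb w=P_Lb+Db',
\]
where $a,a',b,b'$ are images of $w$ under uniformly bounded Fourier multipliers. Hence
\[
\Lambda|W^+||S^j\nb w|\les\nu|P_Ra\,P_Lb|+(\Lambda^2+|P_Ra|^2)|Db'|+\Lambda^2|Da'|+\Lambda^3\om .
\]
The first term is $\OO_2$ by \eqref{bil}, and the others are $\OO_2$ as above, uniformly in $j$.
\end{proof}

We call a function on $I\times\Z$ \emph{negligible} if its integral $\int_I\sum_k$ is $O(\ld\nu^2)$. Products $\OO_1\OO_2$ are negligible, in particular $O(\Lambda^3\om'^2)$ and $O(\om_+^2\om_-^3)$. Since $\sum_k\om^4\les\ld\nu^2$, the functions $\dt a$ and $\LL a$ are negligible whenever $a=O(\om^4)$. We will use without comment that $\Lambda\om\le\om'$; thus $\om^3=\OO_1$, $\om^4=\OO_2$, and $\ld^3\om^4\les\Lambda^3\om'^2$.

By \eqref{zeta}, $(\mu-\Delta)\zeta=O(\om')$. The formula for the kernel of $(\mu-\Delta)^{-1}$ then gives
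\begin{equation}\label{zeta2}
|\Delta\zeta|+\ka|\nb\zeta|+\ka^2|\zeta|\les\om'.
\end{equation}
Let $g=\phi e^\zeta$, where $\phi=1$ in the case of \eqref{key1}. By Lemma~\ref{LEM:volt}~(iii), $\LL\psi=\OO_1$. Hence \eqref{chain} yields
\begin{equation}\label{gbd}
\begin{gathered}
\LL\zeta=\OO_1,\qquad\LL g=O(\ld^3)+\OO_1,\\
|g|\les1,\qquad|\nb g|\les|\nb\phi|+\om_+\les\Lambda,\qquad|\Delta g|\les\ld^2+\om'.
\end{gathered}
\end{equation}
Since $D\psi=e^\zeta D\zeta+O(\om^2)$, we see from \eqref{fexp}, \eqref{zeta}, and \eqref{wrel} that
\begin{equation}\label{split}
\phi(D\psi)f=\beta g\,D\zeta\,\big((\mu-\Delta)\zeta\big)^3-\beta(-1)^kg\,D\zeta\,(Dw)^3+O(\Lambda^3\om'^2).
\end{equation}
We treat the first two terms in the next two subsections.

\subsection{Normal interactions}

\begin{lemma}\label{LEM:normal}
The function $g\,D\zeta\,((\mu-\Delta)\zeta)^3$ is negligible.
\end{lemma}

\begin{proof}
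Write $a\equiv0$ if $ga$ is negligible. By summation by parts, $\nb O(\om^2\om'^2)\equiv0$. Let
\[
\Xi_k=\big(\zeta_{k+1}-\zeta_k,\ \tfrac12\sqrt\mu(\zeta_{k+1}+\zeta_k)\big).
\]
By \eqref{zeta} and \eqref{zeta2}, $|\Xi|\les\om$ and $|\nb\Xi|+\ka|\Xi|\les\om'$. Let $\Phi$ be a quartic form on $\R^2$, and let $\Phi_j$ be the coefficient of $\tau^j$ in $\Phi(\frac12(\Xi_k+\Xi_{k-1})+\tau(\Xi_k-\Xi_{k-1}))$. We claim that
\begin{equation}\label{null}
\Phi_3\equiv0\qquad\text{and}\qquad\mu\Phi_1\equiv0 .
\end{equation}

Integrating by parts and using \eqref{gbd}, we have $\LL\Phi(\Xi)\equiv0$. Also $\Phi'(\Xi)\LL\Xi\equiv0$, because $\LL\zeta=\OO_1$, while $\nb(g\Phi'(\Xi))$ and $\ka g\Phi'(\Xi)$ are $O(\om^2\om')=\OO_2$. Thus the right-hand side of \eqref{chain} with $a=\Xi$ is $\equiv0$. Its first term is $O(\om^2\om'^2)$, so we may shift that term by one site. This gives
\[
0\equiv T_\Phi(\Xi_k,\Xi_{k-1})-T_\Phi(\Xi_{k-1},\Xi_k)=-\Phi_3 .
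\]
Since $\mu\Phi(\Xi)=O(\om^2\om'^2)$, we also have $0\equiv\mu(\Phi(\Xi_k)-\Phi(\Xi_{k-1}))=\mu\Phi_1+\frac\mu4\Phi_3$. This proves \eqref{null}.

Put $a=\sqrt\mu(\zeta+\frac14\Delta\zeta)$, $d=\frac12D\zeta$, and $e=\Delta\zeta$. Then $\frac12(\Xi_k+\Xi_{k-1})=(d,a)$ and $\Xi_k-\Xi_{k-1}=(e,\sqrt\mu\,d)$, and so
\[
\begin{array}{c|c|c}
\Phi(x,y)&\Phi_3&\mu\Phi_1\\ \hline
x^4&4de^3&4\mu d^3e\\
y^4&4\mu^{3/2}ad^3&4\mu^{3/2}a^3d\\
x^2y^2&2\mu d^3e+2\mu^{1/2}ade^2&2\mu^{3/2}ad^3+2\mu a^2de
\end{array}
\]
Hence $d(\sqrt\mu\,a)^je^{3-j}\equiv0$ for $j=0,1,2,3$. The lemma follows, since $(\mu-\Delta)\zeta=\sqrt\mu\,a-(1+\frac\mu4)e$.
\end{proof}

\subsection{Umklapp interactions}

On $\Gamma=\{\theta\in\T^4:\theta_1+\dots+\theta_4=\pi\}$, we consider the resonance function $\Pi_0=\sum_{j=1}^4\sin\theta_j$ and the three products
\[
\Pi_l=(\cos\theta_i-\cos\theta_j)(\cos\theta_l-\cos\theta_4),\qquad\{i,j,l\}=\{1,2,3\},\quad i<j .
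\]

\begin{lemma}\label{LEM:div}
There exist $a_{il}\in C^\infty(\Gamma)$ such that
\[
\sin\theta_1\sin\theta_2\sin\theta_3=\sum_{i=1}^3\sum_{l=0}^3a_{il}\,\Pi_l\sin\theta_i .
\]
\end{lemma}

\begin{proof}
By a partition of unity, it suffices to work near one point. If some $\Pi_l$ is nonzero there, we divide by it. Suppose that all four vanish. From $\Pi_1=\Pi_2=\Pi_3=0$, three of the four cosines agree. The corresponding angles are $(\alpha,\alpha,\alpha)$ or $(\alpha,\alpha,-\alpha)$ in some order, and $\Pi_0$ equals $(6-4\sin^2\alpha)\sin\alpha$ or $2\sin\alpha$, respectively. Therefore all $\theta_j\in\{0,\pi\}$.

At such a point, $\sin\theta_1,\sin\theta_2,\sin\theta_3$ are local coordinates, and they generate the ideal $\mathfrak m$ of smooth germs vanishing there. It suffices to prove $\mathfrak m^3\subset\mathfrak m\mathfrak I$, where $\mathfrak I=(\Pi_0,\dots,\Pi_3)$. This statement is invariant under permutations of the four angles and under adding $\pi$ to all of them. So we may assume that the point is $(0,0,0,\pi)$. The leading Taylor terms of the $\Pi_l$ are then $2(\theta_1+\theta_2+\theta_3)$ and $\theta_j^2-\theta_i^2$. Modulo these polynomials,
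\[
\theta_3=-\theta_1-\theta_2,\qquad\theta_1^2=\theta_2^2=-2\theta_1\theta_2 .
\]
Hence $\theta_1^3=-2\theta_2^3=4\theta_1^3$, and all cubic monomials vanish modulo them. Thus each cubic monomial is an element of $\mathfrak m\mathfrak I$ plus a combination of cubic monomials with coefficients in $\mathfrak m$. Solving this linear system, whose matrix is close to the identity, completes the proof.
\end{proof}

Let $\K=-D\nb(\mu-\Delta)^{-1}$ and $\K_1=\K(1+S^{-1})=-D^2(\mu-\Delta)^{-1}$. As $D\nb=(1+S)\Delta$, both are convolutions whose kernels $(k_j)$ satisfy
\begin{equation}\label{ker}
\sum_jk_j=0,\qquad\sum_j(1+\ka|j|)|k_j|\les1 .
\end{equation}
By \eqref{zeta} and \eqref{wrel}, $(\mu-\Delta)\zeta=-\nb W^++e_1+\ld e_2$ with $e_1=O(\om_+^2)$ and $e_2=O(\om_+)$. Hence
\begin{equation}\label{Dzeta}
D\zeta=\K W^++y=\K_1w+y+O(\Lambda\om),\qquad y=D(\mu-\Delta)^{-1}(e_1+\ld e_2).
\end{equation}
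The term $O(\Lambda\om)$ makes a negligible contribution to \eqref{split}. Thus Proposition~\ref{PROP:key} follows from \eqref{split}, Lemma~\ref{LEM:normal}, and the next two lemmas.

\begin{lemma}\label{LEM:um1}
We have $\big|\int_I\sum_k(-1)^kg\,(\K_1w)(Dw)^3dt\big|\les\ld\nu(\nu+\eta_\ka)$.
\end{lemma}

\begin{proof}
Let $u=\K_1w$ and $u_4=gu$. The symbol of $\K_1$ is $O(|\sin\theta|/(\ka+|\sin\theta|))$. So \eqref{wN} and Lemma~\ref{LEM:short} give $\|u\|_\U\les\eta_\ka+\nu$. Also $|u|\les\om$ and $|\nb u|=|\K Dw|\les\om'$. From \eqref{gbd} and the product rule
\begin{equation}\label{prod}
\LL(ab)=a\LL b+b\LL a+(1-S^{-1})(\nb a\nb b),
\end{equation}
we obtain $\LL u_4=\OO_1$. Similarly, $\Delta u_4=g\Delta u+O(\Lambda\om')$.

We apply Lemma~\ref{LEM:div} and expand the $a_{il}$ in Fourier series in $(\theta_1,\theta_2,\theta_3)$. This writes $\sum_k(-1)^ku_4(Dw)^3$ as a combination, with summable coefficients, of the sums over $k$ of $(-1)^k$ times
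\[
\sum_{j=1}^4(Du_j)\prod_{i\ne j}u_i\qquad\text{or}\qquad(u_1\Delta u_2-u_2\Delta u_1)(u_3\Delta u_4-u_4\Delta u_3).
\]
Here $u_1,u_2,u_3$ are translates of $w,w,Dw$ in some order.

The first expression equals $\sum_j(\LL u_j)\prod_{i\ne j}u_i-\dt(u_1u_2u_3u_4)$. The terms with $j\le3$ are $\OO_2\,\om^3$, and the term with $j=4$ is $\OO_1\,\om^2\om'$. So its contribution is $O(\ld\nu^2)$.

In the second expression, $u_3\Delta u_4-u_4\Delta u_3=g(u_3\Delta u-u\Delta u_3)+\OO_2$. We have $\|w\|_\U\les\sqrt\ld$ and $\|Dw\|_\U\les\nu$. By \eqref{bil} and the Cauchy-Schwarz inequality, its contribution is $\les\ld\nu\|u\|_\U+\ld^2\nu\les\ld\nu(\nu+\eta_\ka)$.
\end{proof}

\begin{lemma}\label{LEM:um2}
The integral $\int_I\sum_k(-1)^kg\,y\,(Dw)^3dt$ is $O(\ld^{3/2}\nu)$. If $\phi=1$, it is $O(\ld\nu(\nu+\eta_\ka))$.
\end{lemma}

\begin{proof}
By \eqref{Weq}, $\LL W^+=D(W^+-Z^+)+F^+$, and $W^+-Z^+=O(\Lambda\om_+)$. Hence \eqref{Dzeta} and \eqref{gbd} give
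\begin{equation}\label{ybd}
|y|\les\om_+,\qquad|\nb y|\les\Lambda\om,\qquad\LL y=D\big(\OO_1+O(\Lambda\om_+)\big)+\OO_2 .
\end{equation}
Let $Y_k=(-1)^k(w_k-w_{k-1})$. Then $|Y|\les\om_-$, $\nb Y=-(-1)^kDw$, and $(\dt-D)Y=\OO_2$. For $\Phi(x)=x^3$ we have $T_\Phi(a,b)=(a-b)^2(a+2b)$. Using \eqref{chain} and shifting one term, we get
\[
-(-1)^k(Dw)^3=(\nb Y)^3=\LL(Y^3)-2D(Y^3)-3Y^2(\dt-D)Y+\nb O(\om\om'^2).
\]
After multiplication by $gy$, the last two terms are negligible.

The term $gy\LL(Y^3)$ is negligible as well. Indeed, by integration by parts and \eqref{prod}, it suffices to consider $yY^3\LL g$, $\nb g\,\nb y\,\nb(Y^3)$, and $gY^3\LL y$. The first two are negligible by \eqref{gbd} and \eqref{ybd}. For the third, we use \eqref{ybd}, sum by parts, and note that $D(gY^3)=O(\om_-^2\om')$. This leaves $\OO_1\,\om^2\om'$, $O(\Lambda\om_+\om_-\cdot\om\om')$, and $\OO_2\,\om^3$, all of which are negligible.

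It remains to treat $gyD(Y^3)$. Since $Dy=-\K_1(e_1+\ld e_2)$,
\[
\sum_kgyD(Y^3)=\ld\langle gY^3,\K_1e_2\rangle+O\Big(\sum_k\big(\om_++\|\nb\phi\|_{L^\infty}\big)\om_+\om_-^3\Big).
\]
The term $\om_+^2\om_-^3$ is negligible. The other terms are bounded by
\[
\ld\int_I\sum_k\om_+\om_-^3\,dt\les\ld\|\om\,\om_+\om_-\|_{L^2}\|\om\|_{L^2}\les\ld^{\frac32}\nu ,
\]
which proves the first claim.

If $\phi=1$, only $\ld\langle gY^3,\K_1e_2\rangle$ has to be improved. By \eqref{ker}, it equals
\[
\ld\sum_jk_j\big\langle e_2,\ (S^jg-g)S^jY^3+g(S^jY^3-Y^3)\big\rangle .
\]
Since $|g-1|\les\ka^{-1}\om_+$ and $\ld\le\ka$, the first part contributes $O(\om_+^2\om_-^3)$. For the second, Plancherel's identity and \eqref{wN} give
\[
\|S^jY-Y\|\les(1+\ka|j|)N_\ka(\nb Y)=(1+\ka|j|)N_\ka(Dw)\les(1+\ka|j|)\eta_\ka .
\]
By \eqref{ker}, its integral is $\les\ld\|\om_+\om_-^2\|_{L^2}|I|^{1/2}\eta_\ka\les\ld\nu\eta_\ka$.
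\end{proof}

\section{Global uniform bounds for the FPU system}\label{SEC:bdd}

We now consider a family of solutions with $h\to0$ on $J=[0,Th^{-3}]$. We take $\ld=Kh$ with a large fixed $K\ge4$. From now on, implicit constants may depend on $T$, $K$, $s$, and the size of the data, and $\nu=\ld+\sup_J\|w\|_B$. Note that $J$ is a union of $O(h^{-1})$ intervals of length at most $c_0\ld^{-2}$.

We write $N_\ka(t)=N_\ka(\gamma(t))$ and $\eps=\|\gamma(0)\|$. By \eqref{rhat}, with absolute constants,
\begin{equation}\label{scale}
N_{Lh}(\tfrac t{h^3})\sim h^{\frac12}\sum_\pm\|(L+|\dx|)^{-1}r^h_\pm(t)\|_{L^2},\qquad\|\gamma(\tfrac t{h^3})\|^2=2h^3\sum_\pm\|r^h_\pm(t)\|_{L^2}^2 .
\end{equation}
If the data are bounded in $H^s$ with $-1\le s\le0$, then $\eps\les h^{\frac32+s}$. If they converge in $H^s$ and $s<0$, then $\eps=o(h^{\frac32+s})$, as one sees by splitting at a large fixed frequency. In particular $\eps\to0$. So the solutions are global for small $h$, and the conservation of the Hamiltonian gives
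\begin{equation}\label{ham}
\|\gamma(t)\|^2=(1+O(\eps))\eps^2 .
\end{equation}

\subsection{Bounds in Sobolev spaces}

\begin{proposition}\label{PROP:H-1}
Suppose that $r^h_\pm(0)$ is bounded in $H^{-1}$ and $\eps=o(h^{1/2})$. If $K$ is large enough, then for small $h$ the condition \eqref{H} holds on $J$. Moreover, $\nu=o(h^{1/2})$, and
\begin{equation}\label{almost}
E_\ka(\gamma^\pm(t))=E_\ka(\gamma^\pm(0))+o(h)\qquad\text{uniformly in }t\in J,\ \ld\le\ka\le1 .
\end{equation}
\end{proposition}

\begin{proof}
Suppose that \eqref{H} holds on an initial subinterval of $J$. There, \eqref{wrel} and \eqref{ham} give $\|Dw\|\les\eps+\nu\sqrt\ld$. Hence $\nu^2\les\ld^2+\sqrt\ld(\eps+\nu\sqrt\ld)$, and so $\nu^2\les\ld^2+\sqrt\ld\,\eps=o(h)$.

Replacing $\gamma(t)$ by $\gamma^-(-t)$ replaces $w_k(t)$ by $-(-1)^kw_k(-t)$, and preserves $\nu$ and $\eta_\ka$. Summing \eqref{key1} over $O(h^{-1})$ intervals, we thus get for both signs
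\begin{equation}\label{incr}
|E_\ka(\gamma^\pm(t))-E_\ka(\gamma^\pm(0))|\les\nu\Big(\nu+\sup_{[0,t]}N_\ka+h\ka^{-\frac12}\Big)=o(h).
\end{equation}
By \eqref{scale}, $N_\ld(0)/\sqrt\ld$ is as small as we wish when $K$ is large. Then \eqref{incr} and \eqref{coer} improve \eqref{H} by a factor $2$ for small $h$, and a continuity argument finishes the proof.
\end{proof}

\begin{proposition}\label{PROP:Hs}
Let $-1<s<0$. If $r^h_\pm(0)$ is bounded in $H^s$, then $r^h_\pm$ is bounded in $C([0,T];H^s)$ for small $h$. If $r^h_\pm(0)$ converges in $H^s$, then
\begin{equation}\label{equi}
\lim_{L\to\infty}\limsup_{h\to0}\sup_{0\le t\le T}\|(L+|\dx|)^sr^h_\pm(t)\|_{L^2}=0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\sigma=1+s\in(0,1)$. Proposition~\ref{PROP:H-1} applies. We will show that for $\ld\le\ka\le1$,
\begin{equation}\label{env}
\sup_JN_\ka\les N_\ka(0)+\vartheta_h+\mathbf 1_{\{\sigma<\frac12\}}h\ka^{-\frac12},
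\end{equation}
where $\vartheta_h\les h^{\frac12+\sigma}$, and $\vartheta_h=o(h^{\frac12+\sigma})$ for convergent data. We take $\ka=L'h$, multiply by $h^{-1/2}(L')^\sigma$, and sum the squares over $L'=2^jL\le h^{-1}$, $j\ge0$. By \eqref{scale} and the frequency support of $r^h_\pm$, this gives for $K\le L\le h^{-1}$
\[
\sup_t\|(L+|\dx|)^sr^h_\pm(t)\|_{L^2}\les\sum_\pm\|(L+|\dx|)^sr^h_\pm(0)\|_{L^2}+h^{-\frac12-\sigma}\vartheta_h+\mathbf 1_{\{\sigma<\frac12\}}L^{\sigma-\frac12},
\]
and both claims follow.

To prove \eqref{env}, we note from \eqref{wN}, \eqref{ham}, and \eqref{scale} that for $\ld\le M\le1$,
\begin{equation}\label{dyad}
\|P_Mw(t)\|\les N_M(t)+hM^{-\frac12},\qquad N_M(t)\les\eps M^{-1},\qquad N_M(0)\les h^{\frac12+\sigma}M^{-\sigma}.
\end{equation}
For $M<\ld$ we use $\|P_Mw\|\les h^{1/2}$.

\step{Case 1}{$\sigma<\frac12$.}
By \eqref{incr} and \eqref{coer}, \eqref{env} holds with $\vartheta_h=\nu$. We use it for $M\le M_0$, and \eqref{dyad} for $M>M_0$, to get
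\[
\nu\les h|\log h|+\sum_MM^{\frac12}\min\big(h^{\frac12+\sigma}M^{-\sigma},\eps M^{-1}\big)+M_0^{\frac12}\nu+M_0^{-\frac12}\eps .
\]
Fixing $M_0$ small, we obtain $\nu\les h^{\frac12+\sigma}$. If $\eps=o(h^{\frac12+\sigma})$, then $\nu=o(h^{\frac12+\sigma})$ by dominated convergence.

\step{Case 2}{$\sigma\ge\frac12$.}
Now $\eps\les h$, and Case 1 with $\sigma=\frac5{12}$ gives $\nu\les h^{11/12}$. Let $I=[t_0,t_1]\subset J$ with $|I|\le c_0\ld^{-2}$. We split $Dw$ at $M\sim h^{1/2}$, using $\|\om\|_{L^\infty}\les\nu$ for the low part and \eqref{tri} for the high part. This yields
\[
\|\Lambda^2Dw\|_{L^2}\les h(\eps+\nu h^{\frac12})+h^{-\frac34}\nu^3+h^{\frac14}\nu^2\les h^2 .
\]
By \eqref{weq} and Lemma~\ref{LEM:short}, $\|\LL w\|_{L^1\ell^2}\les h$. Let
\[
X(t)=h+\max_\pm\sup_{\ld\le\ka\le1}\big(\ka E_\ka(\gamma^\pm(t))\big)^{\frac12},
\]
so that $X(0)\les h$. From \eqref{wrel}, \eqref{str}, and \eqref{dyad},
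\[
\|\gamma\|_{L^4_t\ell^\infty}\les h^{-\frac12}\nu^2+\sum_MM^{\frac34}\|P_Mw\|_\U\les h+\sum_MM^{\frac34}\min\big(M^{-\frac12}X(t_0),hM^{-1}\big)\les(hX(t_0))^{\frac12}.
\]
By \eqref{Weq} and \eqref{Fbd}, $|\dt E_\ka|\les E_\ka^{1/2}\eps\|\gamma\|_{\ell^\infty}^2$. Hence $E_\ka(\gamma^\pm)^{1/2}$ varies by $O(\eps X(t_0))$ on $I$. So $X$ grows at most by a factor $1+O(h)$ on each of $O(h^{-1})$ intervals, and $X\les h$ on $J$. Summing the variations, we obtain \eqref{env} with $\vartheta_h=\eps$.
\end{proof}

\subsection{Local smoothing}

\begin{proposition}\label{PROP:kato}
Under the assumptions of Proposition~\ref{PROP:H-1}, take $\ka=\ld$, so that $W=W^+$. Let $\chi_k(t)=\operatorname{sech}^2(h(\frac k2-t)-x_0)$. Then, uniformly in $x_0\in\R$,
\[
\int_J\sum_k\chi\big(|\nb W|^2+W^4+\gamma^2\big)dt\les1,\qquad\int_J\sum_k\chi|F|\,dt=o(1).
\]
\end{proposition}

\begin{proof}
Let $\mathcal D=\sum\chi|\nb W|^2$. Since $\|W\|^2\les h$, we have
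\begin{equation}\label{GN}
\sum\chi W^4\les h\|\chi^{\frac12}W\|\,\|\nb(\chi^{\frac12}W)\|\les h^{\frac32}\mathcal D^{\frac12}+h^3,\qquad\sum\chi\gamma^2\les\mathcal D+h^3 .
\end{equation}
As $\chi_k\le e^{h|k-l|}\chi_l$ and $K\ge4$, \eqref{Fbd} gives
\begin{equation}\label{Floc}
\sum\chi(|F|+|f|)\les(1+\ld^{-1}\nu)\,\nu\sum\chi\gamma^2=o(1)(\mathcal D+h^3).
\end{equation}

Let $\phi_k(t)=\tanh(h(\frac k2-t)-x_0)$. Then $\nb\phi\sim h\chi$ and $\LL\phi=O(h^3)$. By \eqref{Weq},
\[
\frac d{dt}\sum\phi\rho=-\sum_k(\nb\phi)_k(\rho_k+\rho_{k+1}-Z_kZ_{k+1})+\langle\phi Z,F\rangle+O(h^4).
\]
Let $x$ and $y$ be the values of $W$ at the even and the odd site of $\{k,k+1\}$. By Taylor's theorem,
\[
\rho_k+\rho_{k+1}-Z_kZ_{k+1}=\tfrac12(x-y)^2+\tfrac\ld2(x^2-y^2)+\tfrac16(x-y)^3+O\big((\ld^2+x^2+y^2)(x^2+y^2)\big).
\]
Since $Z=\A^*\psi$, $\A F=-Df$, and $|\psi|\le\frac12$, we also have
\[
\langle\phi Z,F\rangle=\langle\phi D\psi,f\rangle+O\Big(h\sum\chi(|F|+|f|)\Big).
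\]
Combining these with \eqref{GN} and \eqref{Floc}, we find for small $h$ that
\[
\frac d{dt}\sum\phi\rho\le-ch\mathcal D+Ch^4+\langle\phi D\psi,f\rangle
\]
for some $c,C>0$. We integrate over $J$, using $\sum\rho\les h$ and \eqref{key2} on $O(h^{-1})$ intervals. This gives $\int_J\mathcal D\,dt\les1$, and \eqref{GN} and \eqref{Floc} finish the proof.
\end{proof}

\section{Uniqueness for the limiting equation}\label{SEC:uniq}

In this section we work on $\R$, with KdV normalized as $q_t+q_{xxx}=6qq_x$. Let
\[
\mathcal G_\vk(m)=m_t+m_{xxx}-\dx(2m^3-6\vk^2m),
\]
so that $\mathcal G_\vk(\vk+v)=0$ is the Gardner equation for $v$. For smooth $m$, Miura's identity reads
\begin{equation}\label{miura}
q_t+q_{xxx}-6qq_x=(\dx+2m)\,\mathcal G_\vk(m),\qquad q=m_x+m^2-\vk^2 .
\end{equation}
If $a\in\vk+L^2$ with $\vk>0$, then $\dx+a$ has an inverse with kernel $\mathbf 1_{y<x}e^{-\int_y^xa}=O(e^{-\vk|x-y|/2})$. In particular, $q$ has at most one preimage $m\in\vk+L^2$. We denote it by $m_\vk[q]=\vk+v_\vk[q]$.

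The norm of $(\dx+2\vk)^{-1}:L^1\to L^2$ is $(4\vk)^{-1/2}$. By contraction, $v_\vk[q]$ exists and depends smoothly on $q$ when $\|(\dx+2\vk)^{-1}q\|_{L^2}\le\frac14\sqrt\vk$, and on this set
\begin{equation}\label{bilip}
\tfrac12\|v_\vk[q]-v_\vk[\wt q]\|_{L^2}\le\|(\dx+2\vk)^{-1}(q-\wt q)\|_{L^2}\le\tfrac32\|v_\vk[q]-v_\vk[\wt q]\|_{L^2}.
\end{equation}

We call $m$ a \emph{Kato solution} with parameter $\vk$ if $m-\vk$ or $m+\vk$ lies in $L^\infty([0,T];L^2)$,
\[
\sup_{x_0\in\R}\|m_x\|_{L^2([0,T]\times[x_0,x_0+1])}<\infty,
\]
and $\mathcal G_\vk(m)=0$ in distributions. By the Gagliardo-Nirenberg inequality, such an $m$ is uniformly locally in $L^6$. If $m$ is a Kato solution, so is $-m$. A bounded subset of $H^s$ is \emph{equicontinuous} if translation is continuous uniformly on it. In $H^{-1}$, this means that $\|(\dx+2\vk)^{-1}q\|_{L^2}\to0$ uniformly as $\vk\to\infty$.

\begin{proposition}\label{PROP:uniq}
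Let $K>0$. Among weakly continuous $v:[0,T]\to L^2$ with equicontinuous range such that $K+v$ is a Kato solution with parameter $K$, $v$ is determined by $v(0)$.
\end{proposition}

\begin{proof}
Take two such solutions with the same data. They are continuous in $L^2_{\rm loc}$. So their images $q=v_x+2Kv+v^2$ are weakly continuous, bounded, and equicontinuous in $H^{-1}$. By \eqref{bilip}, there are a large $K_1$ and a function $\alpha:[K_1,\infty)\to(0,\frac18\sqrt{K_1}]$ tending to $0$ such that both images take values in
\[
\Q=\big\{q\in H^{-1}:\ v_\vk[q]\text{ exists and }\|v_\vk[q]\|_{L^2}\le\alpha(\vk)\text{ for all }\vk\ge K_1\big\}.
\]
We may also assume $\|v\|_{L^2}\le\frac18\sqrt{K_1}$. The set $\Q$ is translation invariant, bounded, and equicontinuous. By \eqref{bilip}, $v_\vk[\Q]$ is precompact in $L^2_{\rm loc}$. Hence, by uniqueness of preimages, $v_\vk$ is weakly continuous on $\Q$.

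Let $\mathcal C$ be the class of weakly continuous $q:[0,T]\to\Q$ such that $m_\vk[q]$ is a Kato solution for every $\vk\ge K_1$.

\step{Step 1}{change of parameter.}
Let $m$ be a Kato solution with parameter $\ka$ and $\|m\mp\ka\|_{L^2}\le\frac18\sqrt{K_1}$, such that $q=m_x+m^2-\ka^2$ takes values in $\Q$. We claim that $n=m_\vk[q]$ is a Kato solution for every $\vk\ge K_1$. In particular, our two solutions belong to $\mathcal C$.

The difference $d=n-m$ solves $d_x=\vk^2-\ka^2-(n+m)d$. It is a constant plus an $L^2$-function, and $d_x\in L^1+L^2$. So $d$ is bounded, and then $d_x\in L^2$, uniformly in $t$. Hence $n_x$ satisfies the required bound.

Let $m_j$ be space-time mollifications of $m$ on a compact subinterval of $(0,T)$. The function $q_j=\dx m_j+m_j^2-\ka^2$ differs from the mollification of $q$ by at most $\frac1{32}K_1$ in $L^1_x$. So $n_j=m_\vk[q_j]$ exists and is smooth, and $d_j=n_j-m_j$ obeys the same bounds as $d$. From
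\[
(\dx+n+n_j)(d_j-d)=(d+d_j)(m-m_j)
\]
we get $d_j\to d$ in $L^2_{\rm loc}$, and so $n_j\to n$ in $L^6_{\rm loc}$. Next, $\mathcal G_\ka(m_j)=\dx e_j$, where $e_j=2((m^3)_j-m_j^3)$ tends to $0$ in $L^2_{\rm loc}$ and is uniformly locally bounded in $L^2$. Applying \eqref{miura} twice, we obtain
\[
\mathcal G_\vk(n_j)=(\dx+2n_j)^{-1}(\dx+2m_j)\dx e_j=\dx e_j-2d_je_j+2(\dx+2n_j)^{-1}\big((\dx d_j+2n_jd_j)e_j\big).
\]
This tends to $0$ in distributions, which proves the claim.

\step{Step 2}{the Darboux transformation preserves $\mathcal C$.}
For $q\in\Q$ and $\ka\ge K_1$, let $\wt q=q-2\dx m_\ka$, which is the image of $-m_\ka$. For $\vk\ge K_1$, let
\begin{equation}\label{G}
G=(\dx+m_\ka+m_\vk)^{-1}1=\int_0^\infty e^{-(\ka+\vk)y+O(\sqrt y)}dy .
\end{equation}
Then $G$ is bounded above and away from $0$, $G-\frac1{\ka+\vk}\in H^1$, and $m_\ka-m_\vk=(\ka^2-\vk^2)G$. Using this identity, one checks directly that
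\begin{equation}\label{darb}
m_\vk[\wt q]=G^{-1}-m_\ka=m_\vk+\dx\log G .
\end{equation}
Consequently,
\[
v_\vk[\wt q]^2-v_\vk[q]^2=-\dx\big(2v_\ka+\dx\log G+2\vk\log((\ka+\vk)G)\big).
\]
This is an integrable function that is the derivative of an $L^2$-function, so its integral vanishes. Hence $\wt q\in\Q$. By Step 1 applied to $-m_\ka$, the map
\[
\mathcal B_\ka q=\wt q(\cdot+\ka^{-1})
\]
preserves $\mathcal C$.

\step{Step 3}{short-time evolution in $\mathcal C$.}
Fix $\vk_1>\vk_2\ge K_1$ and write $m_i=m_{\vk_i}[q]$. Set
\[
b[q]=m_1-m_2,\qquad\bar m=\tfrac12(m_1+m_2),\qquad\mathcal J[q]=2qb-4\vk_1^2m_1+4\vk_2^2m_2 .
\]
The Riccati equations for $m_1$ and $m_2$ give
\begin{equation}\label{bid}
b_x=\vk_1^2-\vk_2^2-2b\bar m,\qquad b_{xx}=6b\bar m^2+\tfrac12b^3-2bq-2(\vk_1^2m_1-\vk_2^2m_2).
\end{equation}
By \eqref{G}, $b\sim1$ on $\Q$. By \eqref{bilip} and the first identity, $q\mapsto b[q]$ is bi-Lipschitz from $\Q\subset H^{-1}$ into $\vk_1-\vk_2+H^1$. In particular, its range is equicontinuous in $H^1$.

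For $q\in\mathcal C$, the equation for $m_i$ reads $\dt m_i=\dx((2q-4\vk_i^2)m_i-q_x)$, so that $\dt b=\dx\mathcal J$. Thus $b$ is Lipschitz in time with values in $H^{-2}$, uniformly over $\mathcal C$. By equicontinuity, $b$ has a uniform modulus of continuity in time in $H^1$. The same then holds for $q$ and $\mathcal J$ in $H^{-1}$. Therefore, for $\Phi\in C_c^\infty(\R)$,
\begin{equation}\label{flow}
\int\Phi\,\big(b[q(t+\tau)]-b[q(t)]\big)dx=-\tau\int\Phi_x\,\mathcal J[q(t)]\,dx+o(\tau)
\end{equation}
as $\tau\to0$, uniformly in $t$ and $q\in\mathcal C$.

\step{Step 4}{expansion of $\mathcal B_\ka$.}
Let $\ka\to\infty$ and $e=v_\ka-\bar m$. By \eqref{G}, $m_\ka-m_i=\ka+O(\sqrt\ka)$, and so $|e|\les\sqrt\ka$. By \eqref{darb}, $b[\wt q]-b$ is the $x$-derivative of
\[
\log\frac{\ka+e-b/2}{\ka+e+b/2}=-\frac b\ka+\frac{be}{\ka^2}-\frac{be^2+\frac1{12}b^3}{\ka^3}+O\big(\ka^{-\frac72}(1+e^2)\big).
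\]
We have $\|v_\ka\|_{L^2}\le\alpha(\ka)\to0$, and $2\ka v_\ka-q=-\dx v_\ka-v_\ka^2\to0$ in $H^{-1}$. Hence, in distributions and uniformly on $\Q$,
\[
be=\tfrac12b_x-\tfrac12(\vk_1^2-\vk_2^2)+\tfrac1{2\ka}bq+o(\ka^{-1}),\qquad be^2=b\bar m^2+o(1).
\]
Comparing with the Taylor expansion of $b(\cdot-\ka^{-1})$, we obtain
\[
b[\wt q]=b(\cdot-\ka^{-1})+\ka^{-3}\dx\big(\tfrac16b_{xx}+\tfrac12bq-b\bar m^2-\tfrac1{12}b^3\big)+o(\ka^{-3}).
\]
By \eqref{bid}, the bracket equals $\frac1{12}\mathcal J$. Thus, with $\tau=\frac1{12}\ka^{-3}$ and uniformly on $\Q$,
\begin{equation}\label{Bexp}
\int\Phi\,\big(b[\mathcal B_\ka q]-b[q]\big)dx=-\tau\int\Phi_x\,\mathcal J[q]\,dx+o(\tau).
\end{equation}

\step{Step 5}{conclusion.}
Let $q\in\mathcal C$ and $0<t\le T$. For a large integer $N$, choose $\ka$ so that $N\tau=t$, and let
\[
a_j=\int\Phi\,b\big[\mathcal B_\ka^jq(t-j\tau)\big]dx,\qquad0\le j\le N .
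\]
By Step 2, $\mathcal B_\ka^jq\in\mathcal C$. Applying \eqref{flow} and \eqref{Bexp} to it at time $t-(j+1)\tau$, we get $a_{j+1}-a_j=o(\tau)$ uniformly in $j$. Hence $b[q(t)]=\lim_{N\to\infty}b[\mathcal B_\ka^Nq(0)]$ in distributions. So $q(0)$ determines $b[q(t)]$, which determines $q(t)$ and $v(t)$.
\end{proof}

\section{Convergence of dynamics}\label{SEC:conv}

\subsection{The limit of the Miura map}

For a sequence $a$, let $\iota a$ be the step function equal to $a_k$ on $\frac h2[k-\frac12,k+\frac12)$. Its Fourier transform is $\frac h2\widehat a(\frac{h\xi}2)\frac{\sin(h\xi/4)}{h\xi/4}$. Comparing with \eqref{rhat}, we get
\begin{equation}\label{iota}
\|h^{-2}\iota\gamma(\tfrac t{h^3})-r^h_+(t)\|_{H^{-1}}\les h^{-\frac12}\eps,\qquad\|a\|_\ld\les h^{\frac12}\|h^{-2}\iota a\|_{H^{-1}}.
\end{equation}

\begin{lemma}\label{LEM:cons}
Let $\ld=Kh$, let $x_h\in\R$, and let $W=W^h$ be sequences such that $h^{-1}\iota W(\cdot+x_h)\to v$ in $L^2$. Then
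\[
h^{-2}\iota\M_\ld(W)(\cdot+x_h)\longrightarrow-\tfrac12(v_x+2Kv+v^2)\qquad\text{in }H^{-1}.
\]
If the functions are only bounded in $L^2$ and converge in $L^2_{\rm loc}$, the conclusion holds in distributions.
\end{lemma}

\begin{proof}
With $a=|W|+|SW|$, we have
\[
\M_\ld(W)=-\nb W-\mathbf 1_{\rm odd}(2\ld W+W^2)+O\big((\ld+a)|\nb W|+(\ld+a)^2a\big).
\]
Since $\|W\|\les h^{1/2}$ and $\|\nb W\|=o(h^{1/2})$, the error contributes $o(1)$ in $L^1+L^2\subset H^{-1}$. The first term gives $-\frac12v_x$. For the second, note that $\iota\mathbf 1_{\rm odd}(\cdot+x_h)\,u\to\frac12u$ in $H^{-1}$ for every $u\in L^1+L^2$, by density. The local statement follows by truncating $W$.
\end{proof}

\subsection{Proof of the continuum limit}

\begin{proof}[Proof of Theorem~\ref{THM:main}~\textup{(i)}]
We first prove convergence in $H^{-1}$. The data satisfy the assumptions of Proposition~\ref{PROP:H-1}.

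\step{Step 1}{the expected limit.}
The function $q(t)=-2u_+(24t)$ solves KdV in the normalization of Section~\ref{SEC:uniq}. It is the limit in $C_tH^{-1}$ of Schwartz solutions $q_j$. Fix $K$ large. By \eqref{bilip}, $v_K[q_j]$ converges to $v_K[q]$ in $C_tL^2$. By \eqref{miura}, each $v=v_K[q_j]$ solves $\mathcal G_K(K+v)=0$, and so
\[
\dt(v^2)+\dx\big((v^2)_{xx}-3v_x^2-3v^4-8Kv^3\big)=0 .
\]
Integrating against $1$ and $\tanh(x-x_0)$ gives the conservation of the $L^2$-norm and uniform local bounds on $v_x$. Hence $K+v_K[q]$ is a Kato solution, and $v_*(t)=v_K[q(t/24)]$ belongs to $C([0,T];L^2)$ and has constant norm.

Take $\ka=\ld=Kh$, so that $W=W^+$. We pass to the moving frame by writing $(\iota_ha)(t,x)=(\iota a(t/h^3))(x+t/h^2)$, and we set $v^h=h^{-1}\iota_hW$. This family is bounded in $L^\infty_tL^2$. We will show that $v^h\to v_*$.

\step{Step 2}{initial data.}
Choose $\wt W$ with $h^{-1}\iota\wt W\to v_*(0)$ in $L^2$. For large $K$, it lies in the ball of Lemma~\ref{LEM:miura}~(ii). By Lemma~\ref{LEM:cons} and \eqref{iota}, both $h^{-2}\iota\M_\ld(\wt W)$ and $h^{-2}\iota\gamma(0)$ tend to $u_{+,0}$ in $H^{-1}$. Hence
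\[
\|W(0)-\wt W\|\sim\|\gamma(0)-\M_\ld(\wt W)\|_\ld=o(h^{\frac12}),
\]
and so $v^h(0)\to v_*(0)$ in $L^2$.

\step{Step 3}{compactness.}
For $L\ge K$ and $|j|\le(Lh)^{-1}$, we have $\|S^jW-W\|\les N_{Lh}(\nb W)$. By \eqref{wN}, \eqref{almost}, \eqref{coer}, and \eqref{scale},
\begin{equation}\label{vequi}
\limsup_{h\to0}\sup_{t}\sup_{|y|\le\frac1{4L}}\|v^h(t,\cdot+y)-v^h(t)\|_{L^2}\les\sum_\pm\|(L+|\dx|)^{-1}u_{\pm,0}\|_{L^2}+L^{-\frac12},
\end{equation}
which tends to $0$ as $L\to\infty$.

Let $\Phi\in C_c^\infty(\R^2)$. In lattice sums, we evaluate $\Phi$ and its derivatives at $(h^3t,h(\frac k2-t))$. With $\mathsf m=\ld+W$, we have $D\Phi=h\Phi_x+\frac{h^3}{24}\Phi_{xxx}+O(h^5)$ and
\[
Z_k-W_k=\tfrac12(-1)^k(\mathsf m_k^2-\ld^2)+\tfrac16(\mathsf m_k^3-\ld^3)+O\big(\ld^3|W_k|+W_k^4\big).
\]
We insert this into \eqref{Weq}. In the oscillating term, we pair each even site with the next one and use $\mathsf m_k-\mathsf m_{k+1}=\gamma_k$. This gives
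\begin{equation}\label{weak}
\begin{split}
\frac d{dt}\sum_k\Phi W={}&\sum_k\Big(h^3\big(\Phi_t+\tfrac1{24}\Phi_{xxx}\big)W+\tfrac h6\Phi_x(\mathsf m^3-\ld^3)\Big)\\
&+\sum_{k\text{ even}}\Big(\tfrac h2\Phi_x\gamma_k(\mathsf m_k+\mathsf m_{k+1})-\tfrac{h^2}4\Phi_{xx}(\mathsf m_{k+1}^2-\ld^2)\Big)\\
&+O\Big(h^4+\sum_k\chi(|F|+hW^4)\Big).
\end{split}
\end{equation}
By Proposition~\ref{PROP:kato}, the error has integral $o(1)$ over $J$. By the same proposition, $v^h$ is bounded in $L^4$, and $h^{-2}\iota_h\gamma$ and $h^{-2}\iota_h\nb W$ are bounded in $L^2$, on the sets $[0,T]\times[x_0,x_0+1]$, uniformly in $x_0$.

For $\Phi$ independent of $t\in[0,T]$, \eqref{weak} therefore shows that $\int\Phi v^h\,dx$ varies by $O(|t-t'|^{1/4})+o(1)$ between times $t$ and $t'$. Together with \eqref{vequi} and the Arzel\`a-Ascoli theorem, this gives a subsequence along which $v^h\to v$ in $L^\infty_tL^2_{\rm loc}$, and hence in $L^3_{\rm loc}$. The limit is weakly continuous, has equicontinuous range, satisfies $v(0)=v_*(0)$, and has $v_x$ uniformly locally in $L^2$.

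\step{Step 4}{identification of the limit.}
Let $m=K+v$. By Lemma~\ref{LEM:cons}, $h^{-2}\iota_h\gamma$ converges weakly in $L^2_{\rm loc}$ to $R=-\frac12(m_x+m^2-K^2)$. By the first equation in \eqref{geq},
\[
\frac d{dt}\sum_{k\text{ even}}\Phi\gamma=-h\sum_k\Phi_x\gamma^-+O\Big(h^3\sum_k\chi|\gamma|\Big).
\]
Integrating in time, we see that any weak limit of $h^{-2}\iota_h\gamma^-$ is independent of $x$. It also lies in $L^\infty_tH^{-1}$ by \eqref{H}, and so it is zero. Hence $h^{-2}\iota_h(\mathbf 1_{\rm even}\gamma)\rightharpoonup\frac12R$. We can now pass to the limit in \eqref{weak} for $\Phi$ supported in $(0,T)\times\R$:
\[
\iint\Big(2\Phi_tv+\tfrac1{12}\Phi_{xxx}v+\Phi_x\big(\tfrac13m^3+Rm\big)-\tfrac14\Phi_{xx}m^2\Big)dx\,dt=0 .
\]
Substituting $R$, we find
\[
24m_t+m_{xxx}=\dx(2m^3-6K^2m).
\]
Thus $m(24t)$ is a Kato solution, and Proposition~\ref{PROP:uniq} gives $v=v_*$. In particular, the whole family converges.

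\step{Step 5}{strong convergence.}
By \eqref{almost} and Step 2, uniformly in $t\in[0,T]$,
\[
\|v^h(t)\|_{L^2}^2=h^{-1}E_\ld(\gamma(\tfrac t{h^3}))+o(1)=\|v_*(0)\|_{L^2}^2+o(1)=\|v_*(t)\|_{L^2}^2+o(1).
\]
Hence $v^h(t_h)\to v_*(t)$ in $L^2$ whenever $t_h\to t$. By Lemma~\ref{LEM:cons} and \eqref{iota}, $u^h_+(t_h)\to u_+(t)$ in $H^{-1}$. By the symmetries of \eqref{geq}, we conclude that $u^h_\pm\to u_\pm$ in $C([-T,T];H^{-1})$.

For $-1<s<0$, convergence in $C([-T,T];H^s)$ now follows from \eqref{equi}. For $s=0$, \eqref{scale} and \eqref{ham} show that $\sum_\pm\|u^h_\pm(t)\|_{L^2}^2\to\sum_\pm\|u_{\pm,0}\|_{L^2}^2$ uniformly in $t$. The solutions $u_\pm$ belong to $C_tL^2$ and have constant $L^2$-norm \cite{Bou}. So weak convergence and convergence of norms again give strong convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:main}~\textup{(ii)}]
By \cite[Theorem~1.1]{Mol}, for $s<-1$ the KdV solution map is discontinuous at some point, from $H^\infty$ with the $H^s$-topology into $\mathcal D'((0,T)\times\R)$. So there are $u_{+,0},u_{j,0}\in H^\infty$ with $u_{j,0}\to u_{+,0}$ in $H^s$, and a test function $\Phi$, such that the solutions satisfy $|\iint\Phi(u_j-u_+)|\ge2$ for all $j$.

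For fixed $j$, let $r^h_-(0)=0$ and let $r^h_+(0)$ be the projection of $u_{j,0}$ onto $|\xi|\le\frac\pi h$. By part (i), we can choose $h=h_j\le\frac1j$ so that the solution is global, $\|r^h_+(0)-u_{j,0}\|_{L^2}\le\frac1j$, and $|\iint\Phi(u^h_+-u_j)|\le1$. This sequence has the stated properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR:rate}]
The proofs of \cite[Proposition~6.3~(i) and Theorem~1.2~(i)]{KL} establish the following local estimate for the stated range of $s$ and $\delta$. If $r^h_\pm(0)$ and $u_\pm(0)$ have $H^s$-norm at most $A$ and $h$ is small, then there are $T_0,C>0$, depending only on $A$, $V$, $s$, and $\delta$, such that
\[
\|u^h_\pm-u_\pm\|_{C([0,T_0];H^{s-\delta})}\le C\big(\|u^h_\pm(0)-u_\pm(0)\|_{H^{s-\delta}}+h^{\frac25\delta}\big).
\]
On $[-T,T]$, the $H^s$-norm of $r^h_\pm(t)$ is bounded uniformly in $h$ by Proposition~\ref{PROP:Hs}, and that of $u_\pm(t)$ by \cite{KVZ}. Since \eqref{KdV} is translation invariant, we may iterate the estimate, in both time directions, a number of times independent of $h$.
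\end{proof}

\end{document}
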